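# Conformal matings with cusped groups exist for all locally connected Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every anti-polynomial of degree $d$ with connected and locally connected Julia set can be conformally mated with every ideal $(d+1)$-gon reflection group. Local connectivity is unnecessary unless there is an irrationally neutral 2-cycle, and in degree two the mating exists for every parameter in the Tricorn. The same theorem proves the Bullett–Freiberger conjecture, in every degree, for all polynomials that have a locally connected Julia set or have no irrationally neutral fixed point. No hyperbolicity, non-recurrence or rigidity is assumed.

## 1. Results

Lee, Lyubich, Makarov and Mukherjee [LLMM] found that certain Schwarz reflections are conformal matings of quadratic anti-polynomials with the ideal triangle group. This raised the question of which maps can be mated with such groups. In the holomorphic setting, Bullett and Freiberger [BF] conjectured that every polynomial of degree $d$ with connected Julia set can be mated with the Hecke group $H_{d+1}$. In both problems cusps must be glued to repelling points, so quasiconformal surgery does not apply.

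### Definitions

Throughout, $f$ is a monic polynomial or anti-polynomial of degree $d\ge2$, with connected Julia set $J$ and filled Julia set $\mathcal K$. Put $\Omega=\mathbb C\setminus\mathcal K$. For orientation-reversing maps, read "antiholomorphic" for "holomorphic". The dilatation of a map $h$ or coefficient $\mu$ is written $K_h$ or $K_\mu$.

Let $\mathcal C=\{x+iy:y>0\}/\mathbb Z$. Let $m(z)=dz$ for polynomials and $m(z)=-d\bar z$ for anti-polynomials. The Böttcher map gives a conformal isomorphism $\psi:\mathcal C\to\Omega$ with $\psi\circ m=f\circ\psi$.

A *polygon* is a Jordan domain $\Pi\subset\mathbb D$ whose boundary meets $\mathbb T$ in a finite nonempty set $A$ of vertices and is smooth elsewhere. Its *lobes* are the components of $\mathbb D\setminus\overline\Pi$.

A *parabolic external map* is a continuous map $g:\overline{\mathbb D}\setminus\Pi\to\overline{\mathbb D}$, holomorphic on the lobes, with the following properties.

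**(E1)** We have $g^{-1}(\mathbb T)=\mathbb T$ and $g(A)=A$, and every arc of $\mathbb T\setminus A$ meets $g^{-1}(A)$. An orientation-preserving homeomorphism $\mathcal E:\mathbb R/\mathbb Z\to\mathbb T$, which we fix, conjugates $m$ to $g$.

**(E2)** There is a polygon $\Pi_1\supset\overline\Pi\setminus A$ with vertex set $g^{-1}(A)$ and with $g(\overline{\Pi_1}\setminus\Pi)\subset\overline\Pi$. Each lobe of $\Pi_1$, with its side, is mapped diffeomorphically onto a lobe of $\Pi$ with its side. Every orbit in $\mathbb D$ reaches $\overline\Pi$.

**(E3)** Let $q\ge1$ be least such that $g^q$ preserves orientation and fixes $A$ pointwise. At each $a\in A$, the two one-sided branches of $g^q$ extend to holomorphic germs $z+c_\pm(z-a)^{p+1}+\cdots$, with $c_\pm\neq0$ and the same $p=p(a)\ge1$.

The standard examples are these.

- The Nielsen map of an ideal $(d+1)$-gon acts on each lobe by reflection in its side. Here $\Pi_1$ consists of $\Pi$ and the adjacent tiles, $p=1$ and $q=2$. For $d=2$ it is the map $\rho$ of [LLMM].
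- The anti-Farey and factor Bowen–Series maps of [LLM] are treated in the same way, with $p=1$ and $q\le2$.
- The Blaschke product $b_d(z)=(z^d+v)/(1+vz^d)$, where $v=\frac{d-1}{d+1}$, has $p=2$ and $q=1$. Take for $\Pi$ a horodisk at $1$ containing $v$, and put $\Pi_1=b_d^{-1}(\Pi)$.

A *conformal mating* of $f$ and $g$ consists of a homeomorphism $h$ of $\widehat{\mathbb C}$, conformal on $\operatorname{int}\mathcal K$, and a conformal isomorphism $\Psi:\mathbb D\to\widehat{\mathbb C}\setminus h(\mathcal K)$, subject to two conditions. First, $\Psi^{-1}\circ h\circ\psi$ has boundary values $\mathcal E$. Second, the map
$$F=\begin{cases}h\circ f\circ h^{-1}&\text{on }h(\mathcal K),\\ \Psi\circ g\circ\Psi^{-1}&\text{on }\Psi(\mathbb D\setminus\Pi)\end{cases}$$
is continuous, and holomorphic as a map to $\widehat{\mathbb C}$ in the interior of its domain.

If $J$ is locally connected, then $\Psi\circ\mathcal E=h\circ\psi$ on the circle, and this is the usual notion of conformal mating.

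### New results

**Theorem A.** *The map $f$ can be conformally mated with the parabolic external map $g$ in each of the following cases:*

- *(a) $J$ is locally connected;*
- *(b) $f^q$ has no irrationally neutral fixed point;*
- *(c) $d=2$ and $g$ fixes every point of $A$.*

**Corollary B.** *Let $f$ be an anti-polynomial of degree $d$ with connected Julia set. Suppose that $J$ is locally connected, or that $f$ has no irrationally neutral 2-cycle, or that $d=2$. Then $f$ can be conformally mated with the Nielsen map of every ideal $(d+1)$-gon. The mating is the Schwarz reflection of a finite disjoint union of quadrature domains.*

**Corollary C.** *Let $f$ be a polynomial of degree $d$ with connected Julia set. Suppose that $J$ is locally connected, or that $f$ has no irrationally neutral fixed point. Then an algebraic correspondence realizes the mating of $f$ with $H_{d+1}$. The conjugacy with $f|_{\mathcal K}$ is a homeomorphism, conformal on the interior.*

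Put $\Theta=\mathcal E^{-1}(A)$. Let $\mathcal O$ be the set of landing points of the external rays with angles in $\Theta$. These are repelling or parabolic periodic points.

**Theorem D.** *In Theorem A, suppose that all points of $\mathcal O$ are repelling. Then the map $h$ that we construct is a David homeomorphism, with $\bar\partial h=0$ almost everywhere on $\mathcal K$. Among such maps $f$, the resulting pair $(F,\Psi)$ determines $f$ up to affine conjugacy.*

Existence remains open only in a restricted case. For Hecke groups, it requires $d\ge3$, an irrationally neutral fixed point and a Julia set that is not locally connected. I do not prove that the matings are unique among all topological realizations.

### Previous results

The best previous general theorem is due to Luo, Lyubich and Mukherjee [LLM]. It gives unique matings when $f$ is geometrically finite, or finitely renormalizable with all cycles repelling. For other maps with all cycles repelling, it gives only a combinatorial mating.

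David surgery was used for subhyperbolic and semi-hyperbolic maps in [LMMN, LMaM]. Haïssinsky's parabolic surgery [Ha] requires that no recurrent critical orbit accumulate on the marked point. The holomorphic quadratic case is treated in [BH, BL, PR]. The analogue of the Bullett–Freiberger conjecture for parabolic rational maps is proved in [BLLM].

Recently, Luo, Mj and Mukherjee [LMjM] mated most cocompact lattices with all polynomials of suitable degree with connected Julia set. For cusped lattices they assume hyperbolicity, and they note the analytic limitation of David surgery.

Theorem A includes infinitely renormalizable maps, maps with Siegel disks, and Julia sets of positive area. Part (b) also includes Julia sets that are not locally connected.

### Method

We take an annulus around a non-periodic preimage of $\mathcal O$ and show that it pulls back with bounded degree along first entries, whatever the critical recurrence. Sums of squared diameters of these pullbacks then replace area estimates. A continuity argument shows that every invariant deformation supported deep inside them is close to the identity, however large its dilatation.

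The nice sets are constructed as in Rivera-Letelier [RL]. The length–area estimates follow ideas of Schramm [Sc] and Heinonen–Koskela [HK]. Related distortion estimates for geometrically finite maps appear in [CT], and pointwise proofs of equicontinuity appear in [BH]. Standard facts from [Mi] and [AIM] are used freely.

## 2. The model conjugacy

**Lemma 2.1.** *There are $y_0>0$ and a locally quasiconformal homeomorphism $\phi:\mathcal C\cup\{i\infty\}\to\mathbb D$, conformal near $i\infty$, with the following properties. Put*
$$\Sigma=\{y_0\le y\le\infty\}\cup\bigcup_{\theta\in\Theta}\{x+iy\in\mathcal C:y\ge|x-\theta|\}.$$

1. *$\phi\circ m=g\circ\phi$ outside $\Sigma$.*
2. *$K_\phi\le C\log(2+1/y)$ on $\Sigma$.*
3. *$\phi$ and $\mathcal E$ give a homeomorphism $\Sigma\cup\Theta\to\phi(\Sigma)\cup A$. Also $\Pi\subset\phi(\Sigma)$ and $g(\phi(\Sigma)\setminus\Pi)\subset\phi(\Sigma)$.*
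4. *For a dense set of $\xi\in\mathbb R/\mathbb Z$, the point $\mathcal E(\xi)$ is a cluster value of $\phi$ at $\xi$.*

*Proof.* Note that $m(\Sigma)\subset\Sigma$.

**Step 1: a first conjugacy.** Let $M_n$ be the complement in $\mathcal C\cup\{i\infty\}$ of the closed half-disks whose diameters join consecutive points of $m^{-n}\Theta$. Choose a homeomorphism $\phi_0:\overline{M_0}\to\overline\Pi$ that equals $\mathcal E$ at the vertices, is a diffeomorphism elsewhere, and is conformal near $i\infty$.

On $\partial M_1$ put $\phi_0=g^{-1}\phi_0m$, with branches chosen according to $\mathcal E$. By reflection, $g$ is locally injective at each point of $g^{-1}(A)\setminus A$. So the same formula defines $\phi_0$ on $\overline{M_1}$ near the vertices in $m^{-1}\Theta\setminus\Theta$. Extend $\phi_0$ over the rest of $M_1\setminus M_0$, diffeomorphically away from the vertices, so that it maps $\overline{M_1}$ homeomorphically onto $\overline{\Pi_1}$.

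Now use $\phi_0=g^{-1}\phi_0m$ inductively on $\overline{M_{n+1}}\setminus M_n$ for $n\ge1$. By (E2), this gives a homeomorphism $\mathcal C\cup\{i\infty\}\to\mathbb D$. It is piecewise a diffeomorphism, hence locally bi-Lipschitz. It is continuous on each $\overline{M_n}$ and equals $\mathcal E$ at the vertices. For small $y_0$ it satisfies (1), (4) and the inclusions in (3).

**Step 2: improving the dilatation near $\Theta$.** Fix $\theta\in\Theta$, put $a=\mathcal E(\theta)$, and let $r_0<y_0$ be small. Define
$$T_\theta=\{\theta+re^{i\alpha}:0\le r\le r_0,\ \pi/4\le\alpha\le3\pi/4\},\qquad \sigma(\theta+re^{i\alpha})=(\log 1/r)^{-1/p}e^{i\alpha}.$$
The map $\sigma$ sends $T_\theta$ onto a quarter disk and has dilatation $p\log(1/r)$. We claim that $\phi_0\sigma^{-1}$ is bi-Lipschitz on the boundary of this quarter disk. Only the vertex needs attention.

Put $\gamma(s)=\phi_0(\theta+e^{-s}e^{i\pi/4})$. Let $G$ be the inverse branch of $g^q$ that maps the lobe on this side of $a$ into itself and fixes this end. Then $G(\gamma(s))=\gamma(s+q\log d)$ for large $s$.

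Extend $G$ by reflection to the double of the lobe. Its orbits on the circle converge to $a$, so all its orbits do, by the Schwarz–Pick lemma. The direction of convergence to a parabolic point is locally constant. Hence all orbits converge tangentially to the circle on this side.

Let $w$ be the Fatou coordinate in that direction, with $w\circ G=w+1$. The curve $s\mapsto w(\gamma(s))$ is injective, locally bi-Lipschitz and equivariant under translation. It is therefore bi-Lipschitz and lies in a horizontal half-strip. For large points of such a strip with $|w_1|\le|w_2|$,
$$|w_1^{-1/p}-w_2^{-1/p}|\asymp\frac{|w_1-w_2|}{|w_1|^{1/p}|w_2|}.$$
Since $w\sim c(z-a)^{-p}$, the function $w^{-1/p}$ is bi-Lipschitz in a narrow sector at $a$. Thus $t\mapsto\gamma(t^{-p})$ is bi-Lipschitz near $0$. The other side of $T_\theta$ is treated in the same way, and its image leaves $a$ in the opposite direction. This proves the claim.

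A bi-Lipschitz embedding of a circle in the plane extends to a bi-Lipschitz homeomorphism of the plane [Tu]. Composing such an extension with $\sigma$ gives a homeomorphism $T_\theta\to\phi_0(T_\theta)$ that equals $\phi_0$ on the boundary and has dilatation $O(\log 1/r)$. Write it as $\phi_0\circ\kappa$.

**Step 3: spreading the change.** If $\xi$ first reaches $\Theta$ after $n$ steps, let $T_\xi$ be the sector of the same shape at $\xi$, with radius $r_0d^{-n}$. Distinct points of $m^{-n}\Theta$ are at least $cd^{-n}$ apart. So for small $r_0$ all these sectors are disjoint, and those with $n\ge1$ miss $\Sigma$.

Lift $\kappa$ to each $T_\xi$ by $m^n$, and let it be the identity elsewhere. Then $\kappa$ preserves $\Sigma$ and commutes with $m$ outside $\Sigma$. The map $\phi=\phi_0\circ\kappa$ has all four properties. ∎

## 3. Tameness

From now on we identify $\Sigma$ with $\psi(\Sigma)$. Put
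$$B=f^{-1}(\mathcal O)\setminus\mathcal O.$$
This is a finite subset of $J$ with no periodic points. Since $f$ is injective near $\mathcal O$, the rays with angles in $m^{-1}\Theta\setminus\Theta$ land in $B$. By Lindelöf's theorem, $\overline\Sigma=\Sigma\cup\mathcal O$. This set is forward invariant and disjoint from $B$.

Write $B_r$ and $\mathcal O_r$ for the open $r$-neighborhoods of $B$ and $\mathcal O$. A *pullback of order $k\ge0$* of an open set $N$ is a component of $f^{-k}(N)$. Its *degree* is the degree of $f^k$ on it. Pullbacks of bounded simply connected domains are simply connected.

**Definition.** The set $\mathcal O$ is *tame* if, for some $\rho>0$, every sequence of pullbacks $U_j$ of $B_\rho$ with $\operatorname{dist}(U_j,\mathcal O)\to0$ satisfies $\operatorname{diam}U_j\to0$.

Theorem A follows from the next two statements.

**Theorem 3.1.** *If $\mathcal O$ is tame, then $f$ can be conformally mated with $g$.*

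**Proposition 3.2.** *In each of the cases (a), (b), (c), the set $\mathcal O$ is tame.*

Theorem 3.1 is proved in Sections 4–6. The proposition uses the following results about a polynomial $P$ with connected Julia set.

- **[BFMOT, Theorem 7.5.2].** Let $X$ be a nondegenerate non-separating continuum in the filled Julia set, with $P(X)\subset X$. Then $X$ contains an invariant parabolic domain, or a fixed point at which no fixed external ray lands.
- **[RY].** Bounded attracting and parabolic Fatou components are Jordan domains.
- **[GM].** Two distinct irrationally neutral fixed points are separated by a pair of fixed rays with a common landing point.
- **[DL].** A quadratic polynomial with an irrationally neutral fixed point is injective on the closure of its critical orbit, which lies in the mother hedgehog.

The last two are needed only for (c).

*Proof of Proposition 3.2.* Put $P=f^q$, and suppose that $\mathcal O$ is not tame.

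**Step 1: a limit continuum.** Choose $r_0$ so small that the first $q$ iterates of $\mathcal O_{2r_0}$ stay away from $B$. We also require that any $P$-orbit remaining in $D(\beta,r_0)\setminus\{\beta\}$, with $\beta\in\mathcal O$, converge to $\beta$ through an attracting petal.

Fix a small $\rho$. Some pullbacks of $B_\rho$ converge in the Hausdorff sense to a nondegenerate continuum $Z$ containing a point $\beta\in\mathcal O$. Their orders tend to infinity, so each $P^n(Z)$ is also a limit of pullbacks of $B_\rho$.

Some $P^n(Z)$ leaves $D(\beta,r_0)$. Otherwise a point of $Z\setminus\{\beta\}$ would have a neighborhood whose $P$-orbit stays in $D(\beta,2r_0)$, and this neighborhood would meet no pullback of $B_\rho$.

A diagonal argument now gives $\rho_j\to0$ and pullbacks $U_j$ of $B_{\rho_j}$, with orders tending to infinity, that converge to a nondegenerate continuum $Y$ containing some $\beta\in\mathcal O$. Every Fatou point has a neighborhood whose orbit stays away from $B$. Hence $Y\subset J$. Put
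$$Y^*=\overline{\bigcup_{n\ge0}P^n(Y)}.$$

**Step 2: barriers.** Call a closed set $\Gamma\not\ni\beta$ a *barrier* if its forward orbit stays at positive distance from $B$. For fixed $n$ and large $j$, the connected set $P^n(U_j)$ misses $\Gamma$ and comes close to $\beta$. Therefore
$$Y^*\setminus\Gamma\ \text{ lies in one component of }\ \mathbb C\setminus\Gamma.\tag{3.1}$$

**Step 3: cases (a) and (b).** Let $X$ be the union of $Y^*$ and its bounded complementary components. Then $P(X)\subset X\subset\mathcal K$ and $X\cap J=Y^*$. By [BFMOT], one of the following three things happens.

*$X$ contains a repelling or parabolic fixed point $\alpha$ whose rays are not fixed.* These rays and $\alpha$ form a barrier. So $Y^*\setminus\{\alpha\}$ lies in one sector at $\alpha$. But $P$ rotates the sectors near $\alpha$ nontrivially, while $\alpha\in Y^*$ and $P(Y^*)\subset Y^*$. This is impossible.

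*$X$ contains an invariant attracting or parabolic domain $\Delta$.* Then $\partial\Delta\subset Y^*$. By [RY], $P|_{\overline\Delta}$ is conjugate to a Blaschke product of degree at least two on $\overline{\mathbb D}$. Choose two repelling periodic points in $\partial\Delta\setminus\{\beta\}$. Join them by an arc in $\Delta$ whose ends are invariant under local inverses of an iterate, and add an external ray at each point.

The orbit of this curve lies in finitely many rays and arcs, which meet $J$ only at periodic points, together with the orbit of a compact subset of $\Delta$. So it is a barrier. It separates $\partial\Delta$, contradicting (3.1).

*$X$ contains an irrationally neutral fixed point.* Case (b) excludes this. In case (a) there are no Cremer points, so $X$ contains a Siegel disk $\Delta$ and $\partial\Delta\subset Y^*$. The disk $\Delta$ is a Jordan domain, and $P|_{\partial\Delta}$ is conjugate to an irrational rotation.

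Take an arc in $\Delta$ between two boundary points, and add external rays landing at them. Since $\psi$ is continuous up to the boundary, the closure of the orbit of this curve meets $J$ only in $\bigcup_i f^i(\partial\Delta)$. That set contains no preperiodic point, so the curve is a barrier. This contradicts (3.1) again.

**Step 4: case (c).** Here $\mathcal O$ consists of fixed points, and we may assume that $P$ has an irrationally neutral fixed point. It suffices to show that the closure $S$ of the critical orbit misses $B$. Indeed, all inverse branches are then defined and uniformly bounded on a fixed neighborhood of $B$, so $\operatorname{diam}U_j\to0$.

For polynomials, $b\in S\cap B$ would give two points $b,f(b)\in S$ with the same image. This contradicts [DL].

Let $f(z)=\bar z^2+c$. At a fixed point of $f$ the derivative of $f^2$ is nonnegative, so the neutral point lies in a 2-cycle. By [GM], its two points are separated by two of the rays $0,\frac13,\frac23$, landing at a common fixed point $\alpha$. After a rotation these are the rays $\frac13,\frac23$. The point $\alpha$ is repelling. Otherwise it would attract the critical orbit, whereas $S$ contains a Cremer point or a Siegel boundary.

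These two rays and their negatives cut the plane into the sector $S_1$ between angles $\frac13$ and $\frac23$, the sector $-S_1$, and a strip $S_0\ni0$. The map $f$ sends $S_0$ two-to-one onto $S_1$, and sends each of $\pm S_1$ univalently onto $\mathbb C\setminus\overline{S_1}$. So the neutral cycle lies in $S_0\cup S_1$.

The usual thickening at $\pm\alpha$ makes $f^2$ quadratic-like on a truncation of $S_0$. This map has an irrationally neutral fixed point, so its filled Julia set $\mathcal K_0\subset\overline{S_0}$ is connected. By straightening and [DL], $f^2$ is injective on $S'=\overline{\{f^{2n}(0):n\ge0\}}\subset\mathcal K_0$.

We have $S=S'\cup f(S')$ and $f(S')\subset\overline{S_1}$. So the only fixed point that $S$ can contain is $\alpha$. If $S$ met $B$, we would have $-\alpha\in S'$, and hence $\alpha\in S'$. This contradicts injectivity. ∎

## 4. Pullbacks of bounded degree

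Assume from now on that $\mathcal O$ is tame. Put
$$E(V)=\bigcup_{k\ge0}f^{-k}(V),\qquad E^+(V)=\bigcup_{k\ge1}f^{-k}(V).$$

Let $N=B_\rho$. We always take $\rho$ so small that the disks of $N$ are disjoint, that $\overline N\cap\overline\Sigma=\emptyset$, and that the closure of every critical orbit meeting $N$ meets $B$.

Call $V\subset N$ *nice* if it consists of one simply connected domain around each point of $B$, and every pullback of $N$ of positive order that meets $V$ is contained in $V$.

**Lemma 4.1.** *For all small $\rho$, there are arbitrarily small nice neighborhoods of $B$.*

*Proof.* Let $N_0=B_{\rho_0}$ be small and as in the definition of tameness. Applying $f$ shows that pullbacks of $N_0$ of positive order that approach $B$ have diameters tending to zero. So for small $\rho$, those that meet $N$ lie in $N_0$.

Put $E_n=\bigcup_{k\le n}f^{-k}N$. We show by induction that each component of $E_n$ lies in a pullback of $N_0$. We have $E_{n+1}=N\cup f^{-1}E_n$. Each component of $f^{-1}E_n$ lies in a pullback of $N_0$ of positive order, so those that meet $N$ lie in $N_0$. This gives the inductive step.

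Thus every arc in $E(N)$ lies in a pullback of $N_0$. Hence components of $E^+(N)$ that approach $B$ have diameters tending to zero.

For small $r$, add to $B_r$ all components of $E^+(N)$ that meet it, and fill in the bounded complementary components. The resulting set is small, and its boundary misses $E^+(N)$. It is therefore nice. ∎

Let $V$ be nice and $z\in E^+(V)$. Let $t\ge1$ be least with $f^t(z)\in V$. The pullback of $V$ of order $t$ that contains $z$ is called an *entry domain* of $V$.

**Lemma 4.2.** *Entry domains of $V$ are pairwise disjoint and have degree at most $2^{d-1}$. If $W$ is one of order $t$, then the pullback $\widehat W\supset W$ of $N$ of order $t$ has degree at most a constant $D(V)$.*

*Proof.* For $1\le j<t$, the pullback $f^j(\widehat W)$ is not contained in $V$. By niceness, it misses $V$.

So for $0\le j<t$, every point of $f^j(W)$ has first positive entry time $t-j$. Distinct entry domains are therefore disjoint, and so are $W,f(W),\dots,f^{t-1}(W)$. Each critical point lies in at most one of the latter sets. This gives the bound $2^{d-1}$.

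Suppose a critical point $c$ lies in $f^j(\widehat W)$, with $1\le j<t$. Its orbit meets $N$, so it meets $V$, at a first time $t_c\ge0$. Since $f^j(\widehat W),\dots,f^{t-1}(\widehat W)$ miss $V$, we have $t-j\le t_c$. Apart from the step $j=0$, critical points thus occur only in the last $\max_c t_c$ steps. Hence the degree is at most $d^{1+\max_c t_c}$. ∎

A *frame* consists of:

- a set $N=B_\rho$ as in Lemma 4.1;
- a nice set $V$ with $\overline V\subset N':=B_{\rho/2}$;
- a set $H\subset\Omega$ consisting of one closed disk in each component of $V$.

Given a frame, let $Q$ be a pullback of $V$ of order $k\ge1$. Let $Q\subset Q'\subset\widehat Q$ be the corresponding pullbacks of $N'$ and $N$, and put $H_Q=Q\cap f^{-k}H$. Define
$$\mathcal Q=\{Q:\ \widehat Q\text{ has degree at most }2^{d-1}D(V)\}.$$
This family contains all entry domains of $V$. Each orbit visits the compact set $H\subset\Omega$ a bounded number of times, so **the sets $H_Q$ have bounded overlap**.

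Let $V_1\subset V$ be nice. Its *landing domains* are its components, together with its entry domains that lie outside $V_1$. They are disjoint, cover $E(V_1)$, and have degree at most $2^{d-1}$.

**Lemma 4.3.** *Let $z$ lie in a landing domain $W$ of $V_1$ of order $t$, and suppose $f^t(z)\in E^+(V)$. Then $z$ lies in some $Q\in\mathcal Q$. The order of $Q$ tends to infinity, uniformly in $z$, as $V_1$ shrinks to $B$.*

*Proof.* Let $U$ be the entry domain of $V$ containing $f^t(z)$. By niceness, $\widehat U\subset V_1$. Let $Q$ be the component of $f^{-t}U$ containing $z$. Then $\widehat Q\subset W$, so Lemma 4.2 gives $Q\in\mathcal Q$. Points close to $B$ follow $\mathcal O$ for a long time, so the order of $U$ is large when $V_1$ is small. ∎

## 5. Estimates independent of the dilatation

Let $\mu$ be the Beltrami coefficient of $\phi\circ\psi^{-1}$ on $\Omega$, extended by zero on $\mathcal K$. By Lemma 2.1, $f^*\mu=\mu$ outside $\Sigma$. Fix $R$ so that $D(0,R)$ contains the support of $\mu$ and all pullbacks of $B_1\cup\mathcal O_1$.

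Call a Beltrami coefficient $\nu$ *admissible* if $\|\nu\|_\infty<1$, it vanishes outside $D(0,R)$, and $f^*\nu=\nu$ outside $\Sigma$. We also call its principal solution $h_\nu(z)=z+O(1/z)$ admissible. Such a map $h$ satisfies $|h(z)-z|\le3R$, and $hfh^{-1}$ is holomorphic outside $h(\overline\Sigma)$.

Fix a frame. Let $\varepsilon_0>0$ be smaller than $\operatorname{dist}(V,\partial N')$ and than the radii of the disks of $H$. Call $h$ *$\delta$-separating* if
$$|z-z'|\ge\varepsilon_0\ \Longrightarrow\ |h(z)-h(z')|\ge\delta.$$
Constants below may depend on the frame and on $\delta$, but not on $\|\nu\|_\infty$.

We use the following standard fact.

**(BD)** Consider a proper holomorphic map of degree at most $D$ between bounded simply connected domains. Each component of the preimage of a set of hyperbolic diameter at most $L$ has hyperbolic diameter at most $L'(L,D)$, and $L'\to0$ as $L\to0$.

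Indeed, for a Blaschke product $G$ of degree at most $D$, the set $\{|G|<s\}$ is covered by $D$ pseudo-hyperbolic disks of radius $s^{1/D}$.

**Lemma 5.1.** *Let $h$ be admissible and $\delta$-separating, let $Q\in\mathcal Q$, and let $u$ be univalent on $h(Q')$. Then*
$$(\operatorname{diam}uh(Q))^2\le C\operatorname{area}uh(H_Q).$$
*In particular,*
$$\sum_{Q\in\mathcal Q}(\operatorname{diam}h(Q))^2\le C.\tag{5.1}$$

*Proof.* Each component of $h(V)$ is connected, lies in a fixed disk, and has distance at least $\delta$ from $\partial h(N')$. So its hyperbolic diameter in $h(N')$ is bounded. Each component of $h(H)$ contains a Euclidean disk of radius $\delta$, and hence a hyperbolic disk of definite radius.

Let $k$ be the order of $Q$. The sets $f^j(Q')$ with $j\le k$ miss $\overline\Sigma$, since $\overline\Sigma$ is forward invariant and misses $N$. So $hf^kh^{-1}$ is proper and holomorphic of bounded degree on $h(Q')$.

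By (BD), $h(Q)$ has bounded hyperbolic diameter in $h(Q')$. By the Schwarz lemma, $h(H_Q)$ contains a hyperbolic disk of definite radius. Koebe's theorem now gives the first claim, and bounded overlap gives (5.1). ∎

The lemma applies in particular to $h=\mathrm{id}$. Likewise, (BD) and Koebe's theorem give
$$\operatorname{diam}Q'\le C_0\operatorname{dist}(x,Q')\qquad\text{for }Q\in\mathcal Q\text{ and }x\notin\widehat Q.\tag{5.2}$$
Put $\mathcal Q_x=\{Q\in\mathcal Q:x\notin\widehat Q\}$.

**Lemma 5.2.** *Given $x\in\mathbb C$, $r_1\in(0,\frac12)$ and positive numbers $\delta,C_1,L$, the following holds for all sufficiently small $r$. Put $\mathcal A=\{r<|z-x|<r_1\}$ and $G=\mathcal A\setminus\bigcup\mathcal Q_x$. If $h$ is admissible and $\delta$-separating, and*
$$\int_{G\cap D(x,t)}K_h\le C_1t^2\log(1/t)\qquad(t\le r_1),\tag{5.3}$$
*then $\operatorname{mod}h(\mathcal A)\ge L$.*

*Proof.* Let $u$ map $h(\mathcal A)$ conformally onto a flat cylinder of circumference $1$. The area of this cylinder is $\mathfrak m=\operatorname{mod}h(\mathcal A)$. Put $v=u\circ h$ and $\lambda=1+C_0$. Let $I=(\lambda r,r_1/\lambda)$ and $\gamma_t=\partial D(x,t)$.

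If $Q\in\mathcal Q_x$ meets some $\gamma_t$ with $t\in I$, then $Q'\subset\mathcal A$ by (5.2). So $u$ lifts to a univalent function on $h(Q')$, and Lemma 5.1 applies. The sums below run over these $Q$.

The curve $v(\gamma_t)$ winds around the cylinder. Hence, for almost every $t\in I$,
$$1\le\int_{\gamma_t\cap G}\|Dv\|\,ds+\sum_{Q\cap\gamma_t\ne\emptyset}\operatorname{diam}v(Q).$$
Multiply by $\omega(t)=1/(t\log(1/t))$ and integrate over $I$. Put $\ell=\int_I\omega\,dt$, and write $\omega$ also for the function $\omega(|z-x|)$.

Summing (5.3) over dyadic annuli gives $\int_GK_h\omega^2\le C(1+\ell)$. By Cauchy–Schwarz, the first term contributes at most $C\sqrt{\mathfrak m(1+\ell)}$.

By (5.2), $\omega$ varies by a bounded factor on each $Q$. Apply Lemma 5.1 to both $h$ and the identity. The second term then contributes at most
$$\sum_Q\operatorname{diam}v(Q)\,\operatorname{diam}Q\,\sup_Q\omega\le C\Big(\sum_Q\operatorname{area}v(H_Q)\Big)^{1/2}\Big(\sum_Q\int_{H_Q}\omega^2\Big)^{1/2}\le C\sqrt{\mathfrak m}.$$
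The last step uses bounded overlap and $\int_{D(x,1/2)}\omega^2<\infty$.

Thus $\mathfrak m\ge c\,\ell^2/(1+\ell)$. Finally, $\ell\to\infty$ as $r\to0$. ∎

**Lemma 5.3.** *Let $h_j(z)=z+O(1/z)$ be quasiconformal maps, conformal outside $D(0,R)$. Suppose that $\bar\partial h_j=0$ almost everywhere outside a countable union of open sets $Y_{ji}\subset D(0,R)$, with*
$$\sum_i(\operatorname{diam}Y_{ji})^2\to0,\qquad \sum_i(\operatorname{diam}h_j(Y_{ji}))^2\le C.$$
*Then $h_j\to\mathrm{id}$ uniformly.*

*Proof.* We drop the index $j$ and put $G=\mathbb C\setminus\bigcup_iY_i$. By Cauchy–Schwarz,
$$s:=\sum_i\operatorname{diam}Y_i\,\operatorname{diam}h(Y_i)\to0.$$
On $G$, the quantity $\|Dh\|^2$ is the Jacobian. So its integral over any fixed bounded part of $G$ is uniformly bounded. For segments or circles $\gamma$ on which $h$ is absolutely continuous and almost everywhere differentiable,
$$\operatorname{diam}h(\gamma)\le\int_{\gamma\cap G}\|Dh\|\,ds+\sum_{Y_i\cap\gamma\ne\emptyset}\operatorname{diam}h(Y_i).\tag{5.4}$$

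Apply this to the circles $\partial D(x,t)$ and integrate against $dt/t$ over $[r,1]$. We get
$$\log(1/r)\operatorname{diam}h(D(x,r))\le C\sqrt{\log(1/r)}+s/r.$$
So the sequence is equicontinuous.

Enclose each $Y_i$ in an open disk of radius $2\operatorname{diam}Y_i$, and let $O$ be the union of these disks. Then $\operatorname{area}O\to0$. Let $\varphi$ be a test function, and let $\gamma$ be a component of the intersection of $O$ with a horizontal line. Integration by parts gives
$$\Big|\int_\gamma\varphi\,\partial_xh\Big|\le C_\varphi\operatorname{diam}h(\gamma).$$
On a given line, each $Y_i$ meets at most one such component. Summing (5.4) and integrating over the lines gives
$$\Big|\int_O\varphi\,\partial_xh\Big|\le C_\varphi\Big(\int_{O\cap G}\|Dh\|+s\Big)\to0.$$
The same holds for $\partial_y$.

Since $\bar\partial h=0$ outside $O$, we conclude that $\bar\partial h_j\to0$ as distributions. Every limit is therefore entire and of the form $z+O(1/z)$, so it is the identity. Convergence near infinity follows from the maximum principle. ∎

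The next statement is the main estimate. It assumes neither a dilatation bound nor separation.

**Proposition 5.4.** *For each $\varepsilon>0$ there is $r>0$ such that every admissible $\nu$ vanishing outside $E(B_r)\cup\mathcal O_r$ satisfies $\|h_\nu-\mathrm{id}\|_\infty<\varepsilon$.*

*Proof.* We may assume $\varepsilon\le\varepsilon_0/3$. Suppose there are counterexamples $\nu_j$ for a sequence $r_j\to0$.

For $0\le t\le1$, the coefficient $t\nu_j$ is admissible, and $h_{t\nu_j}$ depends continuously on $t$. After scaling $\nu_j$, we may therefore assume that $h_j=h_{\nu_j}$ satisfies
$$\|h_j-\mathrm{id}\|_\infty=\varepsilon.$$
Then every $h_j$ is $\varepsilon_0/3$-separating. We will verify the hypotheses of Lemma 5.3, which gives a contradiction.

Fix $\tau\in(0,1)$. By (5.1) for the identity, there is $n$ such that the members of $\mathcal Q$ of order at least $n$ satisfy $\sum(\operatorname{diam}Q)^2<\tau$. Choose a nice $V_1\subset V$ so small that Lemma 4.3 produces only orders at least $n$. Choose $r_*$ with $B_{r_*}\subset V_1$.

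Let $b\in B$ and $r<r_*$. For large $j$, the points of the annulus $\{r<|z-b|<r_*\}$ at which $\nu_j\ne0$ lie in entry domains of $V$. These domains belong to $\mathcal Q_b$, because the orbit of $b$ never returns to $N$. So (5.3) holds with an absolute constant.

By Lemma 5.2, we can choose $r$ so that, for all large $j$, the set $h_j(D(b,r))$ has as small a hyperbolic diameter in $h_j(V_1)$ as we wish. The same is true of $D(b,r)$ in $V_1$.

Let $W$ be a landing domain of $V_1$ of order $t$. The set $W\cap f^{-t}B_r$ has at most $2^{d-1}$ components $Y$. By (BD) and Koebe's theorem, we may fix $r$ so that, for all such $W$ and $Y$ and all large $j$,
$$(\operatorname{diam}Y)^2\le\tau\operatorname{area}W,\qquad(\operatorname{diam}h_j(Y))^2\le\operatorname{area}h_j(W).$$

Now take $j$ large and $z\in E(B_{r_j})$. Let $W$ be its landing domain, of order $t$. If $f^t(z)\in B_r$, then $z$ lies in one of the sets $Y$. Otherwise the orbit enters $B_{r_j}$ after time $t$, and Lemma 4.3 puts $z$ in a member of $\mathcal Q$ of order at least $n$.

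Thus $\{\nu_j\ne0\}$ is covered by the sets $Y$, these members of $\mathcal Q$, and the finitely many disks of $\mathcal O_{r_j}$. The landing domains are disjoint, so the sum of squared diameters of this cover is at most $C\tau$. The corresponding sum for the $h_j$-images is at most $C$, using (5.1) as well. The constant $C$ does not depend on $\tau$.

Since $\tau$ was arbitrary, Lemma 5.3 gives $h_j\to\mathrm{id}$. This is the required contradiction. ∎

## 6. Construction of the mating

We now prove Theorem 3.1.

**Truncation.** For $z\in\Omega$, let $\eta(z)$ be the $y$-coordinate in $\mathcal C$ of the first point of its orbit that lies in $\Sigma$. Put
$$\mu_n=\mu\,\mathbf 1_{\{\eta\ge1/n\}},\qquad h_n=h_{\mu_n}.$$
By Lemma 2.1, $K_\mu\le C\log(2+1/\eta)$. Also $\eta\circ f=\eta$ outside $\Sigma$. Hence $\mu_n$ is admissible, and so is $\mu_n-\mu_{n_0}$ for $n\ge n_0$.

Suppose $\eta(z)$ is small. If $z\in\Sigma$, then $z$ is close to $\mathcal O$. Otherwise the last point of its orbit outside $\Sigma$ lies at small height in a cone at a point of $m^{-1}\Theta\setminus\Theta$, so that point is close to $B$. Thus for each $r>0$ there is $n_0$ such that
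$$\{\eta<1/n_0\}\subset E(B_r)\cup(\Sigma\cap\mathcal O_r).\tag{6.1}$$

**The inverses $h_n^{-1}$ are equicontinuous.** Given $\varepsilon>0$, take $r$ from Proposition 5.4 and $n_0$ from (6.1). For $n\ge n_0$, put $\nu=\mu_n-\mu_{n_0}$. Then $\|h_\nu-\mathrm{id}\|_\infty<\varepsilon$.

The coefficients $\nu$ and $\mu_{n_0}$ live on disjoint sets. So $h_n\circ h_\nu^{-1}$ has dilatation at most $\|K_{\mu_{n_0}}\|_\infty$. It is normalized at infinity and conformal outside a fixed disk, so it lies in a compact family of homeomorphisms.

Consequently there is $\delta(\varepsilon)>0$ such that, for all $n$,
$$|z-z'|\ge3\varepsilon\ \Longrightarrow\ |h_n(z)-h_n(z')|\ge\delta(\varepsilon).\tag{6.2}$$
In particular, for *every* frame, the maps $h_n$ are $\delta$-separating with a common $\delta$.

**An estimate at $\mathcal O$.** For $\beta\in\mathcal O$ and small $t$, we have
$$\int_{\Sigma\cap D(\beta,t)}K_\mu\le Ct^2\log(1/t).\tag{6.3}$$
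To prove this, cut each cone ending at $\beta$ into the pieces $d^{-q(k+1)}\le y\le d^{-qk}$. These are the successive images of one compact set under the local inverse of $f^q$. On the $k$-th piece, $K_\mu\le Ck$.

If $\beta$ is repelling with multiplier $\lambda$ under $f^q$, the $k$-th piece has area $O(|\lambda|^{-2k})$ and distance $\asymp|\lambda|^{-k}$ from $\beta$. If $\beta$ is parabolic with $s$ attracting petals, the repelling Fatou coordinate gives area $O(k^{-2-2/s})$ and distance $\asymp k^{-1/s}$. In both cases, summation gives (6.3).

**The maps $h_n$ are equicontinuous at each $x\in\mathbb C$.** There are three cases.

*(i) The closure of the orbit of $x$ misses $B$.* This includes all $x\in\mathcal O$. Choose a frame with $\overline N$ disjoint from that closure. Then $\mathcal Q_x=\mathcal Q$, and this family covers $E(V)$ near $x$.

By (6.1), $K_\mu$ is bounded outside $E(V)\cup\Sigma$. On $\Sigma$, it is bounded near $x$ unless $x\in\mathcal O$, in which case (6.3) applies. So (5.3) holds uniformly in $n$.

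Lemma 5.2 now gives arbitrarily small annuli around $x$ whose images under all the $h_n$ have arbitrarily large modulus. These images lie in a fixed disk, so equicontinuity at $x$ follows.

*(ii) The orbit of $x$ hits $B$.* Let $k$ be least with $f^k(x)\in\mathcal O$. There is a fixed neighborhood $U$ of $x$ such that $h_nf^kh_n^{-1}$ is holomorphic on $h_n(U)$. Pull back the annuli that (i) provides at $f^k(x)$. Their moduli are divided by the fixed local degree of $f^k$, and the same conclusion follows.

*(iii) The orbit of $x$ accumulates on $B$ without hitting it.* Lemma 4.3 applies to $x$ for arbitrarily small nice sets $V_1$. So $x$ lies in infinitely many members $Q_1,Q_2,\dots$ of $\mathcal Q$. By (5.1), for all $n$ and $k$,
$$\big(\operatorname{diam}h_n(Q_1\cap\dots\cap Q_k)\big)^2\le C/k.$$
This gives equicontinuity at $x$.

**The limit.** A subsequence of $h_n$ converges uniformly to a map $h$. By (6.2) it is injective, so it is a homeomorphism of $\widehat{\mathbb C}$. It is conformal on $\operatorname{int}\mathcal K$.

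On each compact subset of $\Omega$ we have $\mu_n=\mu$ for large $n$. Therefore
$$\Psi=h\circ\psi\circ\phi^{-1}:\mathbb D\to\widehat{\mathbb C}\setminus h(\mathcal K)$$
is conformal.

A homeomorphism of the sphere induces a homeomorphism of prime end compactifications. So $\phi=\Psi^{-1}h\psi$ extends continuously to the circle. By Lemma 2.1(4), the extension is $\mathcal E$.

Define $F$ as in Section 1. By Lemma 2.1(1), $F=hfh^{-1}$ outside $h(\Sigma)$. Outside $h(\overline\Sigma)$, this map is a locally uniform limit of the holomorphic maps $h_nfh_n^{-1}$. So $F$ is holomorphic near every point of $h(\mathcal K\setminus\mathcal O)$. It is holomorphic on the images of the lobes by definition.

It remains to check continuity as $z\to h(\beta)$ within $h(\Sigma)$, for $\beta\in\mathcal O$. By Lemma 2.1(3), after passing to a subsequence, $\Psi^{-1}(z)\to\mathcal E(\theta)$, where the ray $\theta$ lands at $\beta$. Then $g(\Psi^{-1}(z))\to\mathcal E(m\theta)$ within $\phi(\Sigma)$. Hence $F(z)\to h(f(\beta))$.

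This proves Theorem 3.1, and with it Theorem A. ∎

*Proof of Corollary B.* The Nielsen map fixes $A$ and has $q=2$. An irrationally neutral fixed point of $f^2$ has exact period two under $f$. So Theorem A applies.

The boundary of $\Psi(\Pi)$ consists of $d+1$ arcs that meet only at their ends, and $F$ is the identity on it. Hence $\widehat{\mathbb C}\setminus\overline{\Psi(\Pi)}$ has finitely many components, and each is a quadrature domain with Schwarz reflection $F$. ∎

*Proof of Corollary C.* Apply Theorem A with $g=b_d$, and extend $F$ over $\Psi(\Pi)$ by $\Psi b_d\Psi^{-1}$. The extension is continuous, and it is holomorphic except possibly at the single point $h(\mathcal O)$. So it is a rational map of degree $d$.

Its Julia set is $h(J)$, because $h(J)$ is an infinite minimal closed completely invariant set. Thus $\Psi(\mathbb D)$ is a completely invariant, simply connected Fatou component in which orbits converge to a boundary point. It is therefore an immediate basin of a parabolic fixed point of multiplier $1$.

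The main theorem of [BLLM] states that every degree $d$ rational map with such a basin is mated with $H_{d+1}$ by an algebraic correspondence, its filled Julia set being the complement of the basin. Here that complement is $h(\mathcal K)$, and $h$ conjugates $f|_{\mathcal K}$ to $F|_{h(\mathcal K)}$. ∎

## 7. Proof of Theorem D

Assume that $\mathcal O$ is tame and repelling, and fix a frame.

**Nice sets at geometric scales.** By the proof of Lemma 4.1, each $\beta\in\mathcal O$ is surrounded by a small annulus that no arc in $E(N)$ crosses. Near $\beta$, the map $f^q$ sends $E(N)$ into itself and is linearizable. So no such arc crosses any small round annulus about $\beta$ with a large enough ratio of radii. Applying $f$ gives the same statement for $E^+(N)$ at the points of $B$.

The construction in Lemma 4.1 therefore gives nice sets $V_n$ with
$$B_{r_n}\subset V_n\subset B_{\lambda r_n},\qquad r_n=\Lambda^{-n},$$
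for large $n$. Here $\lambda$ is fixed and $\Lambda$ is as large as we like. By self-similarity of $\Sigma$ at $\mathcal O$, we can choose $\Lambda$ so that each set $D(b,r_n/2)\setminus V_{n+1}$ contains a disk $H_{n,b}\subset f^{-1}\Sigma$ of radius at least $cr_n$.

**Exponential decay of area.** Put
$$a_n=\operatorname{area}(E(V_n)\cap\Omega),\qquad Z_n=\Omega\cap E(V_n)\setminus E(V_{n+1}).$$
Let $z\in E(V_{n+1})$, and let $W$ be the landing domain of $V_n$ containing $z$, of order $t$.

Suppose first that $f^t(z)\in V_{n+1}$. Then $z$ lies in a component $Y$ of $W\cap f^{-t}D(b,r_n/2)$, for some $b\in B$. As in Lemma 5.1,
$$\operatorname{area}Y\le C\operatorname{area}(Y\cap f^{-t}H_{n,b}).$$
The sets on the right are disjoint and lie in $Z_n$.

Otherwise, Lemma 4.3 puts $z$ in some $Q\in\mathcal Q$, and $f^t(Q)\subset V_n\setminus V_{n+1}$ by niceness. For large $n$ the orbit of $H$ misses $V_{n+1}$, so $H_Q\subset Z_n$. Also $\operatorname{area}Q\le C\operatorname{area}H_Q$.

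Summing over both families gives $a_{n+1}\le C(a_n-a_{n+1})$. So $a_n$ decays exponentially.

By linearization, $\eta\ge e^{-Cn}$ on $\Omega\setminus(E(V_n)\cup\mathcal O_{r_n})$, and hence $K_\mu\le C'n$ there. Therefore
$$\operatorname{area}\{K_\mu>t\}\le Ce^{-ct}\qquad(t\ge1).$$
This is David's condition. By David's theorem [Da], [AIM, Chapter 20], the limit $h$ of the truncated solutions is the principal David solution for $\mu$. In particular, $\bar\partial h=0$ almost everywhere on $\mathcal K$.

**Injectivity.** Suppose $f_1,f_2$ are mated with $g$ using the same $\phi$. Suppose their David maps $h^{(1)},h^{(2)}$ give the same $\Psi$, after an affine normalization. Put $\chi=(h^{(2)})^{-1}\circ h^{(1)}$.

David maps preserve null sets in both directions, and their inverses lie in $W^{1,2}_{\rm loc}$. For smooth $u$ and a bounded open set $U$,
$$\int_U\|D(u\circ h^{(1)})\|\le\Big(\int_{h^{(1)}(U)}\|Du\|^2\Big)^{1/2}\Big(\int_UK_{h^{(1)}}\Big)^{1/2}.$$
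Approximating $(h^{(2)})^{-1}$ by smooth maps shows that $\chi\in W^{1,1}_{\rm loc}$ and that the chain rule holds.

Thus $\bar\partial\chi=0$ almost everywhere on $\mathcal K(f_1)$. On the complement, $\chi=\psi_2\psi_1^{-1}$ is conformal. By Weyl's lemma $\chi$ is affine, and it conjugates $f_1$ to $f_2$. ∎
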